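\documentclass[reqno,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Cstar}{\mathbb C^{\ast}}
\newcommand{\qPII}{\ensuremath{q\text{-}\mathrm{P}_{\mathrm{II}}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\im}{Im}

\title[Global Linearisation of Discrete Painlev\'e Equations]{Global Linearisation of the Elliptic Painlev\'e Equation and of $q$-Painlev\'e Equations on the Unit Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behaviour of almost every solution of Sakai's elliptic Painlev\'e equation, for almost every elliptic curve and step and for all values of the other eight parameters. Outside a compact set of initial values of measure zero, the solution is a fixed holomorphic function of explicit phases that are at most quadratic in the discrete time. These solutions are equidistributed on the level sets of a real first integral, and they are exactly the stable solutions. The underlying geometric result is that Arnold's linearisation near the anticanonical curve extends to a dense open set of full measure. The same holds for every $q$-Painlev\'e surface with parameters on the unit circle, for almost every $q$ on that circle. Almost every solution of $q$-Painlev\'e II is then a function of time and of the exponential factor in Holroyd's formal bimodal expansion.
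\end{abstract}

\maketitle

\section{Introduction}

Boutroux's description of the first two Painlev\'e transcendents near infinity has two parts \cite{Boutroux}. A few truncated solutions follow a power series, and the general solution oscillates like an elliptic function. For discrete Painlev\'e equations, the first part has a counterpart in the quicksilver solutions \cite{Joshi,JOD}. Holroyd \cite{Holroyd} recently constructed such solutions of the $q$-difference second Painlev\'e equation
\begin{equation}
 f_{n+1}f_{n-1}=\frac{a(1+t_nf_n)}{f_n(f_n+t_n)},\qquad t_n=t_0q^n, \label{eq:qPII}
\end{equation}
with $|q|>1$. Towards the second part, he proposed a formal two-parameter expansion, called \emph{bimodal}, in which $f_n$ is a function of $t_n$ and of the factor
\begin{equation}
 Z_n=(at_0^2\sigma)^nq^{n^2}. \label{eq:phase}
\end{equation}
Here the constant $\sigma$ depends on the solution.

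When $|q|>1$, this factor crosses the range in which the expansion applies in a bounded number of steps. For a description that lasts, it is natural to turn to equations whose coefficients recur. Sakai's classification \cite{Sakai} contains two such classes: the $q$-difference equations with $|q|=1$, and the elliptic equation, from which all the others arise by degeneration. Known asymptotic descriptions of general solutions, such as \cite{Mano,Roffelsen}, require $t_n\to0$ or $t_n\to\infty$. With recurrent coefficients there is no limit point and no small parameter. To our knowledge, the long-time behaviour of the general solution has not been determined unless the coefficients are periodic. We show that an ansatz of the type \eqref{eq:phase} is then exact for all $n$, and that it accounts for almost every solution.

We use the following form of the elliptic equation \cite{KMNOY,KNY}. Embed $E=\C/\Lambda$ as a plane cubic by $P(\zeta)=[\wp(\zeta):\wp'(\zeta):1]$. Choose $u_1,\dots,u_9\in\C$ with sum $\delta$, and at time $t$ mark the points
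\[
 P_1=P(u_1+t),\qquad P_2=P(u_2-t),\qquad P_j=P(u_j)\quad(3\le j\le9).
\]
The cubic through $P_1,P_3,\dots,P_9$ and a general point $x\in\PP^2$ also contains $P_2'=P(u_2-t-\delta)$. Using the group law of this cubic, the equation is
\begin{equation}
 x_{n+1}=\Phi_{n\delta}(x_n),\qquad\text{where}\qquad \Phi_t(x)+P_2'=x+P_1. \label{eq:ell}
\end{equation}

Each discrete Painlev\'e equation acts on a family of rational surfaces that carry an invariant anticanonical curve $D$. Under a Diophantine condition, a small neighbourhood of $D$ is isomorphic to a linear model. This is due to Arnold \cite{Arnold} for smooth $D$ and to Koike \cite{Koike} for cycles of rational curves. Such neighbourhoods have been used to construct semipositive metrics \cite{Brunella} and K3 surfaces \cite{KU}. Some arithmetic condition is needed, by examples of Filip and Tosatti (see the introduction of \cite{CFSTZ}). The linearisation theorems are perturbative, and concern only initial values very close to $D$. Our contribution is to show that the linear model fills the surface up to a null set.

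Two earlier ideas enter the proof. Abasheva and D\'eev \cite{AD} observed that a linearisable elliptic curve can be removed and replaced by a different one, an operation they call the Hopf transform. We use it, together with a version for cycles. Verbitsky \cite{Verbitsky} applied Moore's ergodicity theorem to periods of complex structures, and Lequen \cite{Lequen} used that approach to find linear Levi-flat hypersurfaces in almost every K3 surface. We apply ergodicity to the volume that the linear model fails to cover.

\subsection{Main results}

Theorem~\ref{thm:full} states that, for almost all periods, the maximal linear neighbourhood of $D$ has a complement of measure zero. It covers all surfaces of elliptic type with these periods, and all surfaces of multiplicative type whose parameters have modulus one. In particular, the plane blown up at almost any nine points contains a flat disc bundle over an elliptic curve as a dense open set of full measure. Periods that span a real quadratic or a non-real cubic field are explicit examples.

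Theorem~\ref{thm:elliptic} deduces that almost every solution of \eqref{eq:ell} has the form
\[
 x_n=\Psi\bigl(n\delta,\ \zeta+n(u_1-u_2)+n^2\delta,\ w\lambda^ne^{-\kappa n^2|\delta|^2}\bigr),\qquad \zeta\in\C,\quad 0<|w|<1,
\]
with $\Psi$ holomorphic and independent of the solution. It also gives a proper real first integral, the limiting distribution of these solutions, and a criterion for stability. Theorem~\ref{thm:qPII} gives the corresponding formula for \qPII{}, in which the factor \eqref{eq:phase} appears unchanged.

We do not characterise the good periods by an arithmetic condition. For $q$-difference equations with other parameters off the unit circle, we make no claim of full measure.

\subsection{Outline of the paper}

Section~\ref{sec:linear} introduces the linear models and a number that measures how much of a surface they miss. Section~\ref{sec:full} shows that this number vanishes. Section~\ref{sec:solutions} applies the result to \eqref{eq:ell} and \eqref{eq:qPII}, using a calculation for \qPII{} given in Appendix~\ref{app:qPII}.

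\section{Linear neighbourhoods of the anticanonical curve}
\label{sec:linear}

We first recall the surfaces and their parameters. We then describe the models, prove that they are rigid, and define the maximal linear neighbourhood.

\subsection{Initial value spaces and periods}

By a \emph{Sakai surface} we mean a smooth projective rational surface $Y$ with a meromorphic two-form $\omega$ that has no zeros and has simple poles along a curve $D$, subject to two conditions. First, $D$ is a smooth elliptic curve or a cycle of $\ell\ge1$ rational curves (a rational curve with one node if $\ell=1$). We put $\ell=0$ in the smooth case. Second, $N=\mathcal O_Y(D)|_D$ has degree zero on every component. These are the surfaces of elliptic and multiplicative type in \cite{Sakai}. The initial value space is $X=Y\setminus D$, and $\vol$ denotes the measure $\omega\wedge\bar\omega$ on it.

Let $(\mathbb K,\nu)=(\C,3)$ if $\ell=0$, and $(\mathbb K,\nu)=(\R,2)$ if $\ell\ge1$. We say that $Y$ \emph{has periods} $\chi\in\mathbb K^\nu$ in the following cases.
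\begin{itemize}
\item For $\ell=0$: the one-form $2\pi i\operatorname{Res}\omega$ identifies $D$ with $\C/(\Z\chi_1+\Z\chi_2)$, and $N\cong\mathcal O([0]-[\pm\chi_3])$.
\item For $\ell\ge1$: the integral of $\omega$ over a small torus around a node is $\pm\chi_1$, and $N$ is the element $e^{\pm2\pi i\chi_2/\chi_1}$ of $\Pic^0D\cong\Cstar$.
\end{itemize}
The sign in $N$ is reversed by an automorphism of $D$, so it plays no role. We call $\chi$ \emph{Diophantine} if $\sum\Z\chi_j$ is dense in $\mathbb K$ and, for some $c,A>0$,
\[
 |m\cdot\chi|\ge c|m|^{-A}\qquad\text{for all }m\in\Z^\nu\setminus\{0\}.
\]
These vectors form a Borel set of full measure, invariant under $SL_\nu(\Z)$ and under scaling. When $\ell=0$, density implies that $\chi_1,\chi_2$ are independent over $\R$. From now on $\chi$ is always Diophantine. In particular, $N$ is not torsion.

Let $D^\perp\subset\Pic Y$ be the lattice of classes orthogonal to all components of $D$. Restriction to $D$ is a homomorphism $\mathbf a:D^\perp\to\Pic^0D$ with $\mathbf a(D)=N$. Its values are the parameters of the Painlev\'e equations on $Y$. For $\ell\ge1$ they are the numbers $\exp(2\pi i\chi_1^{-1}\int_C\omega)$ with $C\in H_2(X,\Z)$. They have modulus one exactly when all these integrals are real, and we then call $Y$ \emph{unitary}. Let $\mathcal S_\ell(\chi)$ be the class of Sakai surfaces of type $\ell$ with periods $\chi$, required to be unitary if $\ell\ge1$.

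We use two facts from the classification \cite{Sakai}; for $\ell\ge1$ see also \cite{GHK,Friedman}.
\begin{enumerate}
\item[(S1)] The class $\mathcal S_\ell(\chi)$ is parametrised by the compact torus $A_\chi$ of possible homomorphisms $\mathbf a$ (by two such tori if $\ell=8$). Locally in $(\chi,\mathbf a)$, the surfaces are the fibres of a smooth projective family.
\item[(S2)] For each $\alpha\in D^\perp$, the surfaces with parameters $\mathbf a$ and $\beta\mapsto\mathbf a(\beta)\otimes N^{\alpha\cdot\beta}$ are isomorphic.
\end{enumerate}
The isomorphisms in (S2) are the discrete Painlev\'e maps. The intersection form on $D^\perp/\Z D$ is nondegenerate, and $N$ generates a dense subgroup of the elliptic curve or of the unit circle. Hence the translations in (S2) have dense orbits in each torus $A_\chi$.

\subsection{The linear models}

We define a group $\Gamma_\chi$ of affine maps of $\C^2$, with coordinates $(s,\zeta)$, that preserve $\im s$ and $\omega_0=ds\wedge d\zeta$. We then put
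\[
 M^\ast=M^\ast(\chi)=\{\im s>0\}/\Gamma_\chi .
\]

If $\ell=0$, write $\chi_3=-b_1\chi_1-b_2\chi_2$ with $b_1,b_2\in\R$. The group $\Gamma_\chi$ is generated by the translations
\begin{equation}
 (b_1,\chi_2),\qquad(b_2,-\chi_1),\qquad(1,0). \label{eq:lattice}
\end{equation}
With $w=e^{2\pi is}$, the space $M^\ast$ is the punctured unit disc bundle of a flat unitary line bundle on $\C/(\Z\chi_1+\Z\chi_2)$. By Legendre's relation, this bundle is $\mathcal O([0]-[\pm\chi_3])$. We obtain $M$ by adding the zero section $D_M$.

If $\ell\ge1$, we may assume $\chi_1>0$, since $\chi$ and $-\chi$ describe the same surfaces. The generators of $\Gamma_\chi$ send $(s,\zeta)$ to
\begin{equation}
 (s,\zeta+1),\qquad(s+\chi_1,\zeta),\qquad(s+\chi_2,\zeta+\ell s/\chi_1). \label{eq:heisenberg}
\end{equation}
With $w=e^{2\pi is/\chi_1}$ and $\xi=e^{2\pi i\zeta}$, the space $M^\ast$ is the quotient of $\{0<|w|<1\}\times\Cstar$ by
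\[
 \gamma(w,\xi)=(\mu w,w^\ell\xi),\qquad\mu=e^{2\pi i\chi_2/\chi_1}.
\]
The toric charts with coordinates $(\xi/w^j,w^{j+1}/\xi)$, $j\in\Z$, add an infinite chain of rational curves over $w=0$. The map $\gamma$ shifts the chain by $\ell$ places and acts freely and properly on $\{|w|<1\}$, as in the construction of the Tate curve. The quotient $M$ is the union of $M^\ast$ and a cycle $D_M$ of $\ell$ curves, whose normal bundle is $\mu^{\pm1}$.

In both cases $|w|$ is well defined on $M$, and $\omega_0$ has simple poles along $D_M$. For $0<r\le1$ let $M_r=\{|w|<r\}$. This set retracts onto $D_M$ and is relatively compact if $r<1$. The volume of $M\setminus M_r$ is a positive multiple of $\log(1/r)$ if $\ell=0$, and of $\log^2r$ if $\ell\ge1$.

\begin{theorem}[Arnold \cite{Arnold}, Koike \cite{Koike}]
\label{thm:arnold}
If $Y$ has Diophantine periods $\chi$, then some neighbourhood of $D$ in $Y$ is biholomorphic to a neighbourhood of $D_M$ in $M$, with $D$ corresponding to $D_M$.
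\end{theorem}

\begin{lemma}[Rigidity]
\label{lem:rigid}
Holomorphic and pluriharmonic functions on $M_r$ are constant. A biholomorphism $\phi$ between neighbourhoods of $D_M$ that preserves $D_M$ has, near $D_M$, a lift of the form
\[
 (w,\zeta)\mapsto(\lambda w,\epsilon\zeta+c)\quad(\ell=0),\qquad (w,\xi)\mapsto(\lambda w,cw^j\xi)\quad(\ell\ge1),
\]
where $\lambda,\epsilon,c$ are constants and $j\in\Z$. If $\ell\ge1$, then $|\lambda|=1$.
\end{lemma}

\begin{proof}
A holomorphic function is constant on $D_M$. If it were not constant on $M_r$, the leading term of the difference would be a nonzero section of $N^{-k}$ for some $k\ge1$. This bundle has degree zero on each component and is nontrivial, so it has no such section. A pluriharmonic function is also constant on $D_M$. Its conjugate therefore has no periods, and the first case applies.

Applying this to $\log|\phi^\ast w/w|$ and to $\phi^\ast\omega_0/\omega_0$ gives $\phi^\ast w=\lambda w$ and $\phi^\ast\omega_0=\epsilon\omega_0$. If $\ell=0$, it follows that $\phi^\ast\zeta=\epsilon\zeta+c(w)$. The function $wc'(w)$ is single-valued and vanishes on $D_M$, so $c$ is constant.

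If $\ell\ge1$, the residues at the nodes give $\epsilon=\pm1$. Hence $\phi^\ast\xi=c(w)\xi^\epsilon$, with $c$ meromorphic at $0$. The lift conjugates $\gamma$ to $\gamma^{\pm1}$, and the sign is positive because $\mu^2\ne1$. Thus $c(\mu w)w^{\epsilon\ell}=\lambda^\ell w^\ell c(w)$. Since $\mu$ is not a root of unity, this forces $\epsilon=1$, $c(w)=cw^j$ and $\lambda^\ell=\mu^j$.
\end{proof}

\subsection{The maximal neighbourhood and its defect}

Let $\psi:M_r\to Y$ be an open holomorphic embedding with $\psi(D_M)=D$. By Lemma~\ref{lem:rigid}, $\psi^\ast\omega$ is a constant multiple of $\omega_0$. Comparing residues shows that the constant has modulus one, and equals $\pm1$ if $\ell\ge1$. So $\psi$ preserves volume. If $\ell=0$, we can rescale $w$, and $r$ with it, to arrange that
\begin{equation}
 \vol\bigl(Y\setminus\psi(M_r)\bigr)=\vol(M\setminus M_r). \label{eq:normalise}
\end{equation}
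This identity then holds for all smaller radii as well. We call $\psi$ a \emph{linear neighbourhood}, with \eqref{eq:normalise} required when $\ell=0$.

By Lemma~\ref{lem:rigid} and \eqref{eq:normalise}, two linear neighbourhoods differ near $D_M$ by an automorphism of $M$ that preserves $|w|$. After composition with it, one of them extends the other. There is therefore a maximal linear neighbourhood
\[
 \psi:M_R\longrightarrow U\subset Y,\qquad 0<R\le1,
\]
whose radius and image depend only on $Y$. The set $K=Y\setminus U$ is a compact subset of $X$. We define the \emph{defect} of $Y$ by
\begin{equation}
 v(Y)=\vol K+\vol(M\setminus M_R)<\infty . \label{eq:defect}
\end{equation}

\begin{lemma}[Compact curves]
\label{lem:curves}
Every compact curve in $X$ lies in $K$.
\end{lemma}

\begin{proof}
Consider the function equal to $\log(R/|w|)$ on $U\setminus D$ and to $0$ on $K$. It is continuous, because $\psi(\overline{M_r})$ is compact for $r<R$. It is pluriharmonic where it is positive, so it is plurisubharmonic on $X$. It is therefore constant on an irreducible compact curve. If the constant were positive, the curve would be a compact leaf of the foliation $ds=0$ of $M^\ast$. There is no such leaf, since $N$ is not torsion.
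\end{proof}

\section{Linearisation on a set of full measure}
\label{sec:full}

The defect is determined by the open surface $(X,\omega)$, and this surface has infinitely many compactifications. We exploit this to show that the defect vanishes.

\subsection{Main result and proof outline}

We call a Diophantine vector $\chi$ \emph{regular} if $v(Y)=0$ for every $Y\in\mathcal S_\ell(\chi)$, where $\ell=0$ if $\chi\in\C^3$ and $\ell\ge1$ is arbitrary if $\chi\in\R^2$.

\begin{theorem}[Global linearisation]
\label{thm:full}
Almost every $\chi\in\C^3$ and almost every $\chi\in\R^2$ is regular. So is every $\chi\in\C^3$ whose entries form a basis of a non-real cubic field, and every $\chi\in\R^2$ whose entries form a basis of a real quadratic field.

If $\chi$ is regular and $Y\in\mathcal S_\ell(\chi)$, then the whole model $M$ embeds in $Y$ as a dense open set, whose complement is a compact subset of $X$ of measure zero.
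\end{theorem}

Fix $\ell$ and put
\[
 V(\chi)=\sup\{v(Y):Y\in\mathcal S_\ell(\chi)\}.
\]
Multiplying $\omega$ by a constant shows that
\begin{equation}
 V(c\chi)=|c|^2V(\chi),\qquad c\in\mathbb K\setminus\{0\}. \label{eq:homogeneous}
\end{equation}
The argument now runs as follows.
\begin{enumerate}
\item Changing the compactification of $X$ shows that $V$ is invariant under $SL_\nu(\Z)$ (Proposition~\ref{prop:modular}).
\item Baire's theorem and the Painlev\'e maps show that $V$ is finite and measurable (Lemma~\ref{lem:finite}).
\item By ergodicity, $V$ is constant almost everywhere. By \eqref{eq:homogeneous}, the constant is zero.
\end{enumerate}

\subsection{Change of compactification}

For $\ell=0$, the construction in this subsection is the Hopf transform of \cite{AD}.

\begin{lemma}[Change of basis]
\label{lem:basis}
Let $g\in SL_\nu(\Z)$ and $\chi'=g\chi$. There is a biholomorphism $M^\ast(\chi)\to M^\ast(\chi')$ that preserves $\omega_0$ and multiplies $\im s$ by a positive constant.
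\end{lemma}

\begin{proof}
Let $\ell=0$. Write the generators \eqref{eq:lattice} as $(b_j,c_j)$, $j=1,2,3$, so that $b\in\R^3$, $c\in\C^3$ and $b\times c=\chi$. The vectors $b'=g^{-\mathsf T}b$ and $c'=g^{-\mathsf T}c$ describe another basis of $\Gamma_\chi$, with $b'\times c'=\chi'$. We have $b_3'\ne0$, since otherwise $\chi_1',\chi_2'$ would both be real multiples of $c_3'$. Changing the signs of $b'$ and $c'$ together, we may assume $b_3'>0$. The substitution
\[
 (s,\zeta)\mapsto(s/b_3',\ b_3'\zeta-c_3's)
\]
has determinant one, so it preserves $\omega_0$ and $b'\times c'$. It keeps $b'$ real and sends the third generator to $(1,0)$. These properties force the generators to be \eqref{eq:lattice} with $\chi'$ in place of $\chi$.

Let $\ell\ge1$, and assume as we may that $\chi_1,\chi_1'>0$. Every element of $\Gamma_\chi$ has the form
\[
 (s,\zeta)\mapsto(s+b,\ \zeta+cs+e),\qquad b,c,e\in\R .
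\]
The first generator in \eqref{eq:heisenberg} is central, and the quotient by it is free abelian of rank two. The pair $(b,c)$ is additive. Changing the basis of the quotient by $g$ gives generators with coefficients $(b_j,c_j,e_j)$, $j=1,2$, such that
\begin{equation}
 b_j=\chi_j',\qquad b_1c_2-b_2c_1=\ell . \label{eq:generators}
\end{equation}
For real $\alpha,\beta$, the substitution $\zeta\mapsto\zeta+\alpha s^2+\beta s$ adds $2\alpha b_j$ to $c_j$ and $\alpha b_j^2+\beta b_j$ to $e_j$. It preserves \eqref{eq:generators}, and we choose it so that $c_1=e_1=0$. Then $c_2=\ell/\chi_1'$, and a real translation of $s$ makes $e_2=0$. The generators are now \eqref{eq:heisenberg} with $\chi'$ in place of $\chi$. Both substitutions preserve $\omega_0$ and $\im s$.
\end{proof}

\begin{proposition}[Modular invariance]
\label{prop:modular}
We have $V(g\chi)=V(\chi)$ for all $g\in SL_\nu(\Z)$.
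\end{proposition}

\begin{proof}
Let $Y\in\mathcal S_\ell(\chi)$, with maximal linear neighbourhood $\psi:M_R\to U$. Multiplying $\omega$ by a constant of modulus one, which is a sign if $\ell\ge1$, we may assume $\psi^\ast\omega=\omega_0$. Let $M'$ be the model for $g\chi$. Lemma~\ref{lem:basis} identifies $U\setminus D$ with $M'_{R'}\setminus D_{M'}$ for some $R'\le1$, in such a way that $|w'|$ is a positive power of $|w|$. Gluing $X$ to $M'_{R'}$ along this set gives a compact complex surface
\[
 Y'=X\cup D_{M'} .
\]
On $Y'$ the form $\omega$ has simple poles along $D_{M'}$ and no zeros.

We check that $Y'$ is rational. The kernel of the intersection matrix of the components of $D$ is spanned by $D$, and $[D]\ne0$. The components are therefore independent in $H^2(Y,\mathbb Q)$. As $Y$ is simply connected, $X$ has first Betti number zero. The same holds for $Y'$, because $\pi_1(X)\to\pi_1(Y')$ is onto. All plurigenera of $Y'$ vanish, since $-K_{Y'}$ is effective and nonzero. By the Enriques--Kodaira classification \cite[Chapter VI]{BHPV}, $Y'$ is a projective rational surface.

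Thus $Y'$ is a Sakai surface of type $\ell$ with periods $g\chi$. Being unitary is a property of $(X,\omega)$, so $Y'\in\mathcal S_\ell(g\chi)$. It has the linear neighbourhood $M'_{R'}$, whose complement is $K$. Since $\vol(M'\setminus M'_{R'})=\vol(M\setminus M_R)$, we obtain $v(Y')\le v(Y)$. An extension of this linear neighbourhood to a larger radius would give an extension of $\psi$, again by Lemma~\ref{lem:basis}. Hence it is maximal, and $v(Y')=v(Y)$.

This proves $V(g\chi)\ge V(\chi)$. Applying the same argument to $g^{-1}$ gives equality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:full}}

\begin{lemma}[Finiteness and measurability]
\label{lem:finite}
The function $V$ is finite and Lebesgue measurable on the set of Diophantine vectors.
\end{lemma}

\begin{proof}
Cover the space of parameters $(\chi,\mathbf a)$ by countably many compact sets, over each of which there is a family as in (S1). Choose Hermitian metrics on the surfaces and on the models, continuously in the parameters. In one such set, let $F(r,L,c)$ consist of the parameters for which there is a linear neighbourhood $\psi:M_r\to Y$ with
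\[
 \|d\psi\|\le L,\qquad\|(d\psi)^{-1}\|\le L,\qquad \vol\bigl(Y\setminus\psi(M_r)\bigr)+\vol(M\setminus M_r)\le c .
\]

We claim that $F(r,L,c)$ is closed among the parameters with $\chi$ Diophantine. Along a convergent sequence of parameters, the Arzel\`a--Ascoli theorem gives a locally uniform limit of a subsequence of the maps $\psi$. The limit satisfies both derivative bounds, so it is a local biholomorphism. It is then injective by Hurwitz's theorem, and it maps $D_M$ onto $D$. The volume conditions, including \eqref{eq:normalise}, pass to the limit because
\[
 \vol\bigl(Y\setminus\psi(M_r)\bigr)=\vol\bigl(Y\setminus\psi(M_{r/2})\bigr)-\vol(M_r\setminus M_{r/2}).
\]

The restriction of a maximal linear neighbourhood to any $M_r$ with $r<R$ satisfies the derivative bounds for some $L$. Hence $\{v<c_0\}$ is the union of the sets $F(r,L,c)$ with $r,L,c$ rational and $c<c_0$. So $v$ is a Borel function. The set $\{V>c_0\}$ is the projection of the Borel set $\{v>c_0\}$, and is therefore Lebesgue measurable.

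Now fix $\chi$. Countably many closed sets $F(r,L,c)$ cover the torus $A_\chi$. By Baire's theorem, $v\le c$ on a nonempty open subset for some $c$. By (S2), $v$ is invariant under a group of translations all of whose orbits are dense. Thus $v\le c$ on all of $A_\chi$.
\end{proof}

We use Moore's theorem in the following form \cite{Moore}, \cite[\S2.2]{Zimmer}: if $H$ is a closed noncompact subgroup of $SL_\nu(\R)$, then $SL_\nu(\Z)$ acts ergodically on $SL_\nu(\R)/H$.

\begin{proof}[Proof of Theorem~\ref{thm:full}]
The group $SL_2(\R)$ is transitive on $\R^2\setminus\{0\}$, with stabiliser isomorphic to $\R$. The group $SL_3(\R)$ is transitive on the vectors in $\C^3$ with independent real and imaginary parts, with stabiliser isomorphic to $\R^2$. So $SL_\nu(\Z)$ acts ergodically on $\mathbb K^\nu$ in both cases.

By Proposition~\ref{prop:modular} and Lemma~\ref{lem:finite}, $V$ is equal almost everywhere to a finite constant $V_0$. Equation \eqref{eq:homogeneous} with $c=2$ gives $V_0=4V_0$, so $V_0=0$. This holds for each $\ell$, and hence almost every $\chi$ is regular.

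Suppose next that the entries of $\chi$ form a basis of one of the stated fields. By Dirichlet's theorem, the multiplier ring of the module $\sum\Z\chi_j$ contains a unit $\varepsilon$ of norm one with $|\varepsilon|<1$. Thus $g\chi=\varepsilon\chi$ for some $g\in SL_\nu(\Z)$. The module contains a lattice of $\mathbb K$ and is stable under $\varepsilon$, so it is dense. Liouville's inequality then shows that $\chi$ is Diophantine. Finally,
\[
 V(\chi)=V(g\chi)=|\varepsilon|^2V(\chi)<\infty ,
\]
so $V(\chi)=0$.

If $v(Y)=0$, then $R=1$ and $\vol K=0$ by \eqref{eq:defect}. This is the last assertion.
\end{proof}

\begin{remark}
\label{rem:all}
An isomorphism between two surfaces in $\mathcal S_\ell(\chi)$ maps one maximal linear neighbourhood onto the other, and has there the form given in Lemma~\ref{lem:rigid}. For regular $\chi$, Theorem~\ref{thm:full} therefore linearises all Painlev\'e maps and B\"acklund transformations of these surfaces at once, outside a null set.
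\end{remark}

\section{The general solution}
\label{sec:solutions}

To describe solutions for all time, we need the linearising maps to vary continuously with $t$. We prove this for both equations together, and then treat each in turn.

\subsection{Dependence on time}

For \eqref{eq:ell}, let $B=E$ and $t'=t+\delta$. Let $Y_t$ be obtained by blowing up $P_1,\dots,P_9$ successively on the strict transforms of $E$. It has periods $(\chi_1,\chi_2,\delta)$, where $\Lambda=\Z\chi_1+\Z\chi_2$. For \eqref{eq:qPII} with $q=e^{2\pi i\theta}$ and $\theta\in\R$, let $B$ be the circle $|t|=|t_0|$ and $t'=qt$. The surface $Y_t$ is described in Appendix~\ref{app:qPII} and has periods $(1,4\theta)$. We assume that the periods are Diophantine, so that every forward orbit of $t\mapsto t'$ is dense in $B$.

In both cases the surfaces form a compact family $\mathcal Y\to B$, and their anticanonical curves form a subset $\mathcal D$. The equation defines isomorphisms $\Phi_t:Y_t\to Y_{t'}$. By a \emph{solution} we mean an orbit in $\mathcal Y\setminus\mathcal D$.

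The total map $\Phi$ is continuous at every point that does not lie on a compact curve in some $X_t$. For \eqref{eq:qPII} this is checked in Appendix~\ref{app:qPII}. For \eqref{eq:ell}, $\Phi$ is a product of the elementary transformations that generate the affine Weyl group \cite{Sakai,KMNOY}. Each of these exchanges the order of two blow-ups centred on $D$. It is biholomorphic on the total space, except along the $(-2)$-curve that appears when the centres coincide, and this curve is disjoint from $D$.

We now single out a linearising map $\psi_t$ for each $t$. For \eqref{eq:ell} we have $\mathcal D=E\times E$, and $\Phi$ acts there by
\begin{equation}
 (t,\zeta)\mapsto(t+\delta,\ \zeta+u_1-u_2+2t+\delta). \label{eq:skew}
\end{equation}
The normal bundle $\mathcal N$ of $\mathcal D$ restricts to $N$ on each $\{t\}\times E$. It has degree $-2$ on each $E\times\{\zeta\}$, since the two moving centres contribute $-1$ each. So it is the exterior tensor product of $N$ and a bundle of degree $-2$. Give these factors metrics of constant curvature. The pull-back of $\mathcal N$ to $\C^2$ then has a fibre coordinate $w$ in which
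\begin{equation}
 \|(t,\zeta,w)\|=|w|e^{\kappa|t|^2},\qquad\kappa=\pi/\operatorname{area}(E). \label{eq:norm}
\end{equation}
By Lemma~\ref{lem:rigid}, there is a unique maximal linearising map $\psi_t$, from a disc bundle in $\mathcal N|_{\{t\}\times E}$ to $Y_t$, that induces the identity on the normal bundle. Let $\Phi^0$ be the automorphism of $\mathcal N$ induced by $\Phi$. The map \eqref{eq:skew} preserves the curvature of \eqref{eq:norm}, so $\Phi^0$ multiplies the norm by a constant.

For \eqref{eq:qPII}, we take $\psi_t$ and $\Phi^0$ from Lemma~\ref{lem:coordinates}, with norm $|w|$. In both cases
\begin{equation}
 \Phi_t\circ\psi_t=\psi_{t'}\circ\Phi^0 . \label{eq:conjugacy}
\end{equation}
Let $R(t)<\infty$ be the radius of the domain of $\psi_t$ in the chosen norm.

\begin{lemma}[Uniformity in time]
\label{lem:uniform}
The number $R_0=\inf_BR(t)$ is positive, and $\Phi^0$ preserves the norm. The maps $\psi_t$ together give a homeomorphism from $\{\|\cdot\|<R_0\}$ onto an open neighbourhood of $\mathcal D$ in $\mathcal Y$.
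\end{lemma}

\begin{proof}
Let $F(r,L)$ be the set of $t$ such that $R(t)\ge r$ and $\|(d\psi_t)^{\pm1}\|\le L$ on $\{\|\cdot\|<r\}$. The normalisation of $\psi_t$ is a condition on its first jet, so it passes to limits. As in Lemma~\ref{lem:finite}, $F(r,L)$ is therefore closed. Since the normalised map is unique, $\psi_t$ depends continuously on $t\in F(r,L)$.

By Baire's theorem, some $F(r,L)$ contains a nonempty open set. Finitely many forward translates of this set cover $B$. If $\Phi^0$ multiplies the norm by $c$, then $R(t')=cR(t)$, and so $R_0>0$. Following one orbit in both directions now gives $c=1$.

Fix $r<R_0$. The sets $F(r,L)$ with $L\in\mathbb N$ cover $B$, so one of them contains a nonempty open set. Over this set, $\psi_t$ is continuous in $t$ on $\{\|\cdot\|<r\}$. By Lemma~\ref{lem:curves}, $\Phi$ is continuous at every point in the image of any $\psi_t$. Thus \eqref{eq:conjugacy} carries the continuity to all forward translates, and hence to $B$. The resulting map is injective, and it is open by invariance of domain.
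\end{proof}

\subsection{The elliptic equation}

Fix a metric on $\mathcal Y$. A solution is \emph{stable} if, for each $\epsilon>0$, all solutions with sufficiently close initial values in $Y_0$ stay within $\epsilon$ of it for all $n\ge0$.

\begin{theorem}[General solution of the elliptic equation]
\label{thm:elliptic}
Let $(\chi_1,\chi_2,\delta)$ be regular, and let $u_1,\dots,u_9$ be any numbers with sum $\delta$. There are a constant $\lambda$ with $|\lambda|=1$, a holomorphic map
\[
 \Psi:\{(t,\zeta,w)\in\C^3:|w|<e^{-\kappa|t|^2}\}\to\mathcal Y,\qquad\Psi(t,\zeta,w)\in Y_t,
\]
and a continuous proper function $G:\mathcal Y\setminus\mathcal D\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] The function $G$ is constant along every solution of \eqref{eq:ell}. Its zero set meets each $X_t$ in a compact set of measure zero.
\item[(ii)] The solutions with $G>0$ are exactly
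\begin{equation}
 x_n=\Psi\bigl(n\delta,\ \zeta+n(u_1-u_2)+n^2\delta,\ w\lambda^ne^{-\kappa n^2|\delta|^2}\bigr),\qquad n\in\Z, \label{eq:solution}
\end{equation}
with $\zeta\in\C$ and $0<|w|<1$. On such a solution, $G=-\log|w|$.
\item[(iii)] Each positive level set of $G$ is a compact five-dimensional nilmanifold. Every solution in it is equidistributed with respect to its Haar measure.
\item[(iv)] A solution is stable if and only if $G>0$ on it.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Construction of $\Psi$.} Let $U_t$ be the image of $\psi_t$ and $K_t$ its complement. By Theorem~\ref{thm:full}, $K_t$ has measure zero. Hence, for $r<R_0$,
\[
 \vol\bigl(Y_t\setminus\psi_t\{\|\cdot\|<r\}\bigr)=C\log\bigl(R(t)/r\bigr),
\]
with $C>0$ independent of $t$. The left side is continuous in $t$ by Lemma~\ref{lem:uniform}. So $R$ is continuous and invariant, and therefore constant. Rescaling the norm and the coordinate $w$, we arrange $R=1$. The maps $\psi_t$ now form an open embedding $\Psi$ of the unit disc bundle of $\mathcal N$, which is holomorphic on each fibre.

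To prove that $\Psi$ is holomorphic in $t$, work over a small disc $\Delta\subset E$. We extend the identity of $\mathcal N$, order by order, to a formal isomorphism over $\Delta$ between the neighbourhoods of $\mathcal D$ in $\mathcal N$ and in $\mathcal Y$. The obstructions and the ambiguities lie in $H^1$ and $H^0$ of bundles on $E\times\Delta$ that are extensions of powers $\mathcal N^{-k}$ with $k\ge1$ \cite[\S4]{Grauert}. These groups vanish, over $\Delta$ and on each fibre, because $N$ is not torsion. So the formal isomorphism exists, and its restriction to a fibre is the Taylor series of $\psi_t$.

The Taylor coefficients in $w$ are thus holomorphic in $t$. By continuity and Cauchy's estimates, $\Psi$ is holomorphic near $w=0$. This property spreads along each fibre. Indeed, on a product neighbourhood mapped into a chart, the integral $\oint\Psi\,dt$ over a small triangle is holomorphic in $(\zeta,w)$, so it vanishes identically if it vanishes on an open set. Morera's theorem then applies.

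\emph{Proof of (i) and (ii).} Put $G=-\log\|\Psi^{-1}\|$ on the image of $\Psi$, and $G=0$ elsewhere. The sets $\{\|\cdot\|\le r\}$ with $r<1$ are compact, so $G$ is continuous and proper. It is invariant by \eqref{eq:conjugacy}. This proves (i).

The map $\Phi^0$ covers \eqref{eq:skew} and multiplies $w$ by a holomorphic function of $(t,\zeta)$. As $\Phi^0$ preserves \eqref{eq:norm}, the modulus of this function is $\exp\{\kappa(|t|^2-|t+\delta|^2)\}$. Hence
\begin{equation}
 w\mapsto\lambda e^{-\kappa\bar\delta(2t+\delta)}w,\qquad|\lambda|=1. \label{eq:multiplier}
\end{equation}
Iterating \eqref{eq:skew} and \eqref{eq:multiplier} from $t=0$ gives \eqref{eq:solution}.

\emph{Proof of (iii).} A positive level set is a circle bundle $\Sigma$ in $\mathcal N$. Its universal cover has coordinates $(t,\zeta,\varphi)$, where $\varphi=\arg w$. Make the cover into a nilpotent group $\mathsf H$ by
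\[
 (t_1,\zeta_1,\varphi_1)(t_2,\zeta_2,\varphi_2)=\bigl(t_1+t_2,\ \zeta_1+\zeta_2,\ \varphi_1+\varphi_2-2\kappa\im(\bar t_1t_2)\bigr).
\]
The argument for \eqref{eq:multiplier} also shows that the deck transformations are left translations. Thus $\Sigma$ is a nilmanifold. The commutator subgroup of $\mathsf H$ is the $\varphi$-axis, so the maximal torus factor of $\Sigma$ is $E\times E$.

By \eqref{eq:skew} and \eqref{eq:multiplier}, $\Phi^0$ is the automorphism $(t,\zeta,\varphi)\mapsto(t,\zeta+2t,\varphi)$ followed by a left translation. It is therefore a unipotent affine transformation of $\Sigma$. By Parry's theorem \cite{Parry}, such a transformation is uniquely ergodic if it is ergodic on the maximal torus factor.

On this factor the map is \eqref{eq:skew}. A character that depends on $\zeta$ has an infinite orbit, up to constant factors, so it cannot occur in the Fourier series of an invariant $L^2$ function. An invariant function of $t$ alone is constant, since $\Z\delta$ is dense in $E$. So \eqref{eq:skew} is ergodic, and (iii) follows.

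\emph{Proof of (iv).} On the fibres over $B$, the map $\Phi^0$ is an isometry for the metrics $|d\zeta|^2+e^{2\kappa|t|^2}|dw|^2$. The map $\Psi$ is uniformly continuous on $\{\|\cdot\|\le r\}$ for $r<1$. So the orbit of every point of $U_0$ is stable.

Suppose that the orbit of some $x\in K_0$ were also stable. Let $F_n:Y_0\to\PP^2$ be the $n$th iterate followed by the blow-down, and let $h_n$ be the class of the pull-back of a line. Then $h_n^2=1$ and $h_n\cdot D=3$. By \eqref{eq:skew},
\[
 h_n|_D=\mathcal O\bigl(3[-n(u_1-u_2)-n^2\delta]\bigr).
\]
This takes infinitely many values, because $\delta$ is not torsion. The intersection form has signature $(1,9)$, so $d_n=h_n\cdot h_0$ is unbounded.

Let $\omega_{\mathrm{FS}}$ be the Fubini--Study form in the class of a line. Along a subsequence with $d_n\to\infty$, the forms $3d_n^{-1}F_n^\ast\omega_{\mathrm{FS}}$ have bounded classes, and we may assume that they converge to a closed positive current $T$. The class of $T$ has square zero, is orthogonal to $[D]$, and has intersection $3$ with $h_0$. It therefore equals $[D]$. Near a point with a stable orbit, Cauchy's estimates bound $dF_n$ uniformly. So $T$ vanishes on $U_0$ and near $x$.

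Write $T=[D]+dd^c\phi$ with $\phi\in L^1(Y_0)$, where $dd^c\log|w|=[w=0]$. On $U_0$, the function $\phi-G$ is pluriharmonic, hence constant by Lemma~\ref{lem:rigid}. Since $K_0$ has measure zero, $\phi-G$ is constant almost everywhere on $Y_0$. Thus $G$ is pluriharmonic near $x$. It has a minimum at $x$, so it vanishes on a neighbourhood of $x$. This contradicts $\vol K_0=0$.
\end{proof}

\begin{remark}
By (i), every solution stays in a compact subset of $\mathcal Y\setminus\mathcal D$. By (iii), every continuous first integral is a function of $G$ on the dense set $\{G>0\}$. The hypergeometric solutions of \cite{KMNOY} lie on compact curves in $X_t$. By Lemma~\ref{lem:curves} they have $G=0$, so they are unstable.
\end{remark}

\subsection{The second $q$-Painlev\'e equation}

A solution of \eqref{eq:qPII}, read as an orbit in $\mathcal Y\setminus\mathcal D$, may pass through the values $0$ and $\infty$. Its initial value is a point of $X_{t_0}$, which contains the torus of pairs $(f_{-1},f_0)\in(\Cstar)^2$ as a subset of full measure.

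\begin{theorem}[General solution of \qPII{} on the unit circle]
\label{thm:qPII}
Let $q=e^{2\pi i\theta}$ with $\theta$ a real Diophantine number, and let $a,t_0\in\Cstar$. There are $R_0>0$ and a continuous map
\[
 \mathcal F:\{|t|=|t_0|\}\times\{0<|w|<R_0\}\times\Cstar\to\PP^1,
\]
holomorphic in the last two variables, such that
\begin{equation}
 \mathcal F(t,\ q^{-4}w,\ q^{10}a^3t^8w^{-6}Z)=\mathcal F(t,w,Z) \label{eq:automorphy}
\end{equation}
and the following statements hold.
\begin{enumerate}
\item[(i)] For all $0<|w|<R_0$ and $k\in\Cstar$, a solution of \eqref{eq:qPII} is given by
\begin{equation}
 f_n=\mathcal F(t_n,w,kZ_n),\qquad Z_n=(at_0^2\sigma)^nq^{n^2},\qquad\sigma=w^{-2}. \label{eq:qsolution}
\end{equation}
The initial values of all other solutions form a compact set $K\subset X_{t_0}$. Every solution stays in a compact subset of $\mathcal Y\setminus\mathcal D$.
\item[(ii)] For almost every $\theta$, and for every quadratic irrational $\theta$, we have $R_0=1$ and $\vol K=0$ whenever $|a|=|t_0|=1$.
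\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal F(t,\cdot,\cdot)$ be the composition of $\psi_t$ with the morphism $y:Y_t\to\PP^1$ of Appendix~\ref{app:qPII}. Lemma~\ref{lem:uniform} supplies $R_0$ and the continuity of $\mathcal F$. Lemma~\ref{lem:coordinates} gives \eqref{eq:automorphy}. It also shows that one step keeps $w$ fixed and multiplies $Z$ by $qa\sigma t_n^2$, which equals $Z_{n+1}/Z_n$. This gives \eqref{eq:qsolution}.

The images of $\{|w|<r\}$, for $r\le R_0$, are invariant open neighbourhoods of $\mathcal D$ whose intersection is $\mathcal D$. Every solution avoids one of them. This completes (i).

If $|a|=|t_0|=1$, then every $Y_t$ belongs to $\mathcal S_6(1,4\theta)$. Theorem~\ref{thm:full} gives (ii).
\end{proof}

\section*{Summary}

For almost all periods, the linear model of the anticanonical curve covers a Sakai surface of elliptic type, or of unitary multiplicative type, up to a null set. The reason is that the uncovered volume is invariant under an ergodic arithmetic group, while it scales quadratically with the periods.

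For the elliptic Painlev\'e equation this gives a formula for almost every solution, a proper real first integral, equidistribution, and a complete criterion for stability. For \qPII{} with parameters on the unit circle, almost every solution is a function of time and of the factor \eqref{eq:phase}, for all $n$.

\appendix

\section{Linearising coordinates for \qPII}
\label{app:qPII}

With $(x,y)=(f_{n-1},f_n)$ and $t=t_n$, equation \eqref{eq:qPII} is the map
\[
 \Phi_t(x,y)=\Bigl(y,\ \frac{a(1+ty)}{xy(y+t)}\Bigr).
\]
It preserves $\omega=(2\pi i)^{-2}\,dx\wedge dy/(xy)$. Blow up $(0,\infty)$ and $(\infty,0)$ in $\PP^1\times\PP^1$. This gives a toric surface whose boundary is a cycle of six $(-1)$-curves $D_0,\dots,D_5$. The surface $Y_t$ is obtained by blowing up one point on each of them, as listed in the third column below. The row $j=6$ records the return to $D_0$ after one circuit.

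\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c|c}
 j&D_j&\text{centre}&\text{leading term of }W&W^j/\xi\text{ on }D_j\\ \hline
 0&y=0&x=-q/t&qxy/(tx+q)&1/x\\
 1&x=0&y=-1/t&xy/(1+ty)&y\\
 2&(0,\infty)&xy=-a/q&ax/\{t(a+qxy)\}&xy/t\\
 3&y=\infty&x=-t/q&a/\{qy(t+qx)\}&ax/(qt^2)\\
 4&x=\infty&y=-t&a/\{q^2x(y+t)\}&a^2/(q^3t^2y)\\
 5&(\infty,0)&xy=-aq&ay/\{q^2t(xy+aq)\}&a^3/(q^5t^3xy)\\
 6&y=0&x=-q/t&xy/\{q^3(tx+q)\}&a^3/(q^8t^4x)
\end{array}
\]

Near $y=0$ and $y=\infty$, the map $\Phi_t$ is monomial up to a nonvanishing function of $y$. It sends the centres on $D_0,D_2,D_3,D_5$ to the centres on $D_2,D_4,D_5,D_1$ at time $qt$. Over $y\in\Cstar$, the functions $\alpha=(1+ty)/x$ and $\beta=x(y+t)$ present $Y_t$ as the minimal resolution of the projective conic bundle
\[
 \alpha\beta=(1+ty)(y+t).
\]
The surface $Y_{qt}$ has the same presentation over its first coordinate, and $\Phi_t$ becomes $(\alpha,\beta)\mapsto(y\beta/a,\,a\alpha/y)$. The total space of the conic bundle is singular only when $t^2=1$, and its resolution then contains a $(-2)$-curve disjoint from $D$. So $\Phi_t$ is an isomorphism for all $t$, and $\Phi$ is continuous away from these curves.

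The fourth column of the table gives a nowhere vanishing section of $\mathcal O(-D)$ on each component. The entries agree at consecutive nodes, and the last is $q^{-4}$ times the first. Hence $Y_t$ has periods $(1,4\theta)$. The values of $\mathbf a$ are, up to sign, monomials in the coordinates of the centres. So $Y_t$ is unitary if $|a|=|t|=|q|=1$.

\begin{lemma}[Normalised coordinates]
\label{lem:coordinates}
Let $\theta$ be Diophantine. The maximal linear neighbourhood of $Y_t$ can be written as a map $\psi_t(w,Z)$, uniquely determined by
\[
 xZ\to1,\qquad w/(xy)\to t^2/q\qquad\text{at the node }D_0\cap D_1 .
\]
In these coordinates, the deck transformation and the time evolution are
\[
 \gamma(w,Z)=(q^{-4}w,\ q^{10}a^3t^8w^{-6}Z),\qquad\Phi^0(w,Z)=(w,\ qat^2w^{-2}Z).
\]
\end{lemma}

\begin{proof}
Take the toric coordinates $(W,\xi)$ on the universal cover of the model, chosen so that $\xi$ has order $j$ along $D_j$. Rescale them so that $\xi=x$ on $D_0$ and $W/(xy)=1$ at $D_0\cap D_1$. By Lemma~\ref{lem:rigid}, this fixes them uniquely.

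The leading term of $W$ is a nowhere vanishing section of $\mathcal O(-D)$ along the chain, so it is given by the fourth column. The function $W^j/\xi$ is a coordinate on $D_j$ with its zero and pole at the nodes. Multiplying by $W$ at each successive node gives the fifth column.

The map $\gamma$ is monomial. Comparing rows $0$ and $6$ gives
\[
 W\circ\gamma=q^{-4}W,\qquad\xi\circ\gamma=q^{-16}a^{-3}t^4W^6\xi .
\]
The map $\Phi_t$ is monomial by Lemma~\ref{lem:rigid}, and we take the lift that sends $D_0$ to $D_2$. Along $D_0$, the image $(x',y')$ satisfies $x'=y$ and $x'y'=a/(tx)$. Substituting this into row $2$ at time $qt$ and comparing with row $0$ gives
\[
 W'=q^{-2}W,\qquad\xi'=q^{-3}a^{-1}t^2W^2\xi .
\]
The stated formulas follow on putting $w=t^2W/q$ and $Z=1/\xi$.
\end{proof}

\end{document}
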